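\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{conj}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{para}[subsection]{}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\DM}{\mathrm{DM}}\newcommand{\CH}{\mathrm{CH}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\LS}{\mathrm{LS}}\newcommand{\ch}{\mathrm{ch}}\newcommand{\Sing}{\mathrm{Sing}\,}
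\newcommand{\sm}{\smallsetminus}

\begin{document}
\title{The log standard conjecture implies\\ the Beilinson--Soul\'e conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Assume that numerical and homological equivalence coincide on projective log smooth varieties over the standard log point. We deduce the Beilinson--Soul\'e vanishing conjecture in characteristic $0$, Beilinson's rigidity conjecture, the weak Lefschetz conjecture for higher Chow groups, and Beauville's conjectures. We also obtain the motivic $t$-structure on the mixed motives generated by curves and hypersurfaces. Conversely, the assumption follows from the existence of the motivic $t$-structure on all mixed motives.
\end{abstract}

\section*{Introduction}

\begin{para}
Kato, Nakayama and Usui \cite{KNU} embed mixed Hodge structures into log pure ones, and they propose to understand mixed motives through log pure motives in the same way. They leave open how their categories are related to that of Voevodsky (\cite{KNU} A.21).

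In this paper, we show that log pure motives taken modulo \emph{homological} equivalence already govern motivic cohomology in the range of the vanishing conjectures. Our only hypothesis is the log version of Grothendieck's standard conjecture ``numerical $=$ homological''. The conclusion is an Artin vanishing theorem for motivic cohomology (Theorem \ref{main}), from which the conjectures named in the abstract follow (Theorem \ref{cons}).
\end{para}

\begin{para}
We explain the idea in the simplest case. Let $D$ be a smooth ample divisor in a projective smooth variety $P$ of dimension $2q+1$, and let $z$ be a homologically trivial cycle of codimension $q$ on $D$. The weak Lefschetz conjecture predicts that the class of $z$ in $\CH^q(D)_\Q$ extends to $P$.

A general divisor $\{g=0\}\subset D$ of large degree through the support of $z$ has nodes. So does the family of curves $y^2=x^{2e}+g$ over $D$. We glue a copy of $P$ to each of its two sections at infinity, and we \emph{resolve} the nodes. The result $X$ has no reason to be smoothable, but it is log smooth over the standard log point. The exceptional locus contains $q$-cycles which detect a certain cohomology class of $X$, and the class of $z$ modulo $\CH^q(P)_\Q$ is the obstruction to finding an algebraic class with the same intersection numbers. Thus a homologically invisible class becomes visible in a log pure object.
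\end{para}

\begin{para}
We recall earlier work. Hanamura \cite{Ha} constructs the motivic $t$-structure from the standard conjectures, Murre's conjectures, and a vanishing conjecture of Beilinson--Soul\'e type, which is a separate hypothesis there. For Tate motives, see Levine \cite{Le}. Beilinson \cite{Be2} deduces the standard conjectures from the $t$-structure. Ito, Kato, Nakayama and Usui \cite{IKNU} prove that if numerical and homological equivalence coincide for log motives, then their mixed motives modulo homological equivalence form a Tannakian category; this gives no information on homologically trivial classes. Voisin \cite{Vo} obtains statements on Chow groups of general complete intersections from conjectures on cohomology. As far as we know, the Beilinson--Soul\'e conjecture has not been deduced before from any form of the standard conjectures.

Three ideas below have known sources. That a gluing condition in a Chow group obstructs the algebraicity of a class on a singular variety is the mechanism of Bloch's example (\cite{J1} Appendix). That a cycle is detected at the nodes of a hypersurface containing it is used by Thomas \cite{Th}. Proposition \ref{K} is an analogue of the nilpotence theorem for toric varieties (\cite{Gu}, \cite{CHWW}).
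\end{para}

\begin{para}
The results are stated in Section 1. Sections 2--6 prove Theorem \ref{main}, and Section 7 derives its consequences. The Appendix, which uses only \ref{nc} from Sections 2--7, treats the converse direction.
\end{para}

\section{The results}

\begin{para}\label{conv}
Varieties are quasi-projective over $\C$ unless otherwise stated. Let $\DM(X)$ be the triangulated category of motives over $X$ with rational coefficients, with its six operations and its Betti realization (\cite{Ay1}, \cite{Ay2}, \cite{CD}). For $M\in\DM(X)$, put $H^j(X,M)=\Hom(\Q,M[j])$. Pullbacks of $M$ are also denoted by $M$. We write $h(X)$ and $h_c(X)$ for the cohomological motives without and with compact supports, and $H_B$ for Betti cohomology. We use the following facts.

\medskip
(a) If $V$ is smooth, then $H^j(V,\Q(q))=\CH^q(V,2q-j)_\Q$. This is $0$ if $q<0$ or $j>2q$, and is unchanged when a closed subset of codimension $>q$ is removed from $V$.

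(b) For any $X$, the Chern character identifies $KH_0(X)_\Q$ with $\bigoplus_qH^{2q}(X,\Q(q))$ (\cite{Ci}, \cite{CD}).

(c) Projective local complete intersection morphisms have Gysin maps for any coefficients on the target. They are compatible with composition, and $i_*i^*$ is the product with the first Chern class if $i$ is the inclusion of a Cartier divisor. Purity holds for a closed immersion of schemes smooth over a common base, with coefficients coming from that base (\cite{DJK}, \cite{Na}).
\end{para}

\begin{para}
By a \emph{semistable log variety}, we mean a projective strictly semistable log scheme $X$ over the standard log point of $\C$. Its underlying scheme is a $d$-semistable simple normal crossing variety in the sense of Friedman \cite{Fr}. We do not assume that it is smoothable. A log modification $X'\to X$ (\cite{IKNU} 2.3.6) is an isomorphism over the smooth locus of $X$. Hence a $q$-dimensional cycle $\gamma$ on $X$ with support in the smooth locus has an intersection number $\langle\gamma,b\rangle\in\Q$ with each $b\in H^{2q}(X',\Q(q))$. It depends only on the Betti class of $b$.
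\end{para}

\begin{conj}[$\LS_q$, the log standard conjecture]
Let $X$ be a semistable log variety, and let $\gamma$ be a $q$-dimensional cycle with support in the smooth locus of $X$. If $\langle\gamma,b\rangle=0$ for all log modifications $X'$ of $X$ and all $b\in H^{2q}(X',\Q(q))$, then the class of $\gamma$ in $H_{2q}(X(\C),\Q)$ is zero.
\end{conj}

For smooth $X$, this is Grothendieck's conjecture. Our main result is

\begin{thm}\label{main}
Let $q\geq0$ and assume $(\LS_r)$ for $1\leq r\leq q$. Let $U$ be a smooth affine variety of pure dimension $n$. Then the realization map
$$H^j_c(U,\Q(q))\longrightarrow H^j_{c,B}(U)$$
is injective for $j\leq\min(n,2q+1)$. In particular, $H^j_c(U,\Q(q))=0$ if moreover $j<n$.
\end{thm}

\begin{thm}\label{cons}
Assume $(\LS_q)$ for all $q$. Then the following hold.

\medskip
$(1)$ {\rm (Beilinson--Soul\'e conjecture \cite{Be1}, \cite{So}.)} If $V$ is smooth over a field of characteristic $0$, then $H^j(V,\Q(q))=0$ for $j<0$, and also for $j=0$, $q\neq0$.

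$(2)$ {\rm (Rigidity conjecture \cite{Be1}.)} Let $k$ be a field of characteristic $0$ and $k_0$ the algebraic closure of $\Q$ in $k$. Then $H^1(k_0,\Q(q))\cong H^1(k,\Q(q))$ for $q\geq2$. In particular, $K_3^{\rm ind}(\overline\Q)_\Q\cong K_3^{\rm ind}(\C)_\Q$.

$(3)$ {\rm (Weak Lefschetz conjecture; see \cite{Har}, \cite{No}, \cite{Pa} for $m=0$.)} Let $V'$ be a smooth ample divisor in a projective smooth variety $V$. Then $\CH^q(V,m)_\Q\to\CH^q(V',m)_\Q$ is bijective if $2q-m<\dim V'$. If $2q-m=\dim V'$, it is injective and its image contains all homologically trivial classes.

$(4)$ {\rm (Motivic $t$-structure.)} Consider the thick tensor subcategory of $\DM(\C)$ generated by the Tate twists and by the motives of projective smooth curves and of smooth hypersurfaces in projective spaces. It has a bounded $t$-structure whose heart is a Tannakian category, with the Betti realization as a fiber functor.

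$(5)$ {\rm (Beauville's conjectures \cite{Bea}.)} For an abelian variety $A$, we have $\CH^q_{(s)}(A)=0$ for $s<0$, and the cycle map is injective on $\CH^q_{(0)}(A)$.
\end{thm}

By a \emph{motivic $t$-structure}, we mean a bounded $t$-structure on the category of geometric motives over $\C$ for which the Betti realization is $t$-exact and conservative.

\begin{thm}\label{converse}
If a motivic $t$-structure exists, then $(\LS_q)$ holds for all $q$, even if only $X'=X$ is allowed in it.
\end{thm}

\begin{rem}
(1) $(\LS_q)$ follows from the Hodge conjecture for the category $(\mathrm{LM}\flat)$ in \cite{KNU} A.14 (2), and also from its weaker form with $KH_0$ in place of $K_0$; see \ref{star}. So that conjecture implies all of Theorem \ref{cons}.

(2) $(\LS_q)$ also follows from the coincidence of numerical and homological equivalence for the log motives of \cite{IKNU}. Indeed, $\gamma$ is the class of a perfect complex on $X$, and so it defines a morphism of log motives.

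(3) We do not prove $(\LS_q)$ itself. Nor do we obtain the $t$-structure on all geometric motives, and we do not know whether the bound $j\leq2q+1$ can be removed from Theorem \ref{main}.
\end{rem}

\section{Preparation on $K$-theory}

For a simple normal crossing divisor $D=\bigcup D_i$, we put $D_J=\bigcap_{i\in J}D_i$. A motivic cohomology class on $D$ need not come from vector bundles. We show that it does so on a ramified cover.

\begin{prop}\label{K}
Let $D$ be a simple normal crossing divisor in a projective smooth variety $P$, and let $\xi\in KH_0(D)$. There is a finite surjective morphism $P'\to P$ with $P'$ smooth such that the pullback of $D$ is a multiple of a reduced simple normal crossing divisor $D'$, and such that the pullback of $\xi$ lies in the image of $K_0(D')\to KH_0(D')$.
\end{prop}

\begin{proof}
By Kawamata's covering lemma (\cite{La} 4.1.12), there is a tower of finite flat covers $\cdots\to P_1\to P_0=P$ with $P_\nu$ smooth, and simple normal crossing divisors $D_\nu=\sum_iD_{\nu,i}$ with $D_{\nu,i}$ smooth, such that $D_{\nu,i}$ pulls back to $2D_{\nu+1,i}$. We denote the inverse limits by the index $\infty$.

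Let $R$ be the ring of functions on the part of $D_{\infty,J}$ over an affine open set of $P$ (we allow $J=\emptyset$). For a set $I$ disjoint from $J$, let $\mathfrak a_I\subset R$ be the ideal of $\bigcup_{i\in I}D_{\infty,i}$. It is an increasing union of invertible ideals, each of which is the square of the next. Hence $\mathfrak a_I$ is flat and idempotent, and $R_I=R/\mathfrak a_I$ satisfies $R_I\otimes^L_RR_I=R_I$. For $i\in I$, it follows that
$$R_{\{i\}}\otimes^L_{R_I}R_{\{i\}}=R_{\{i\}}\otimes^L_RR_{\{i\}}=R_{\{i\}}.$$
By \cite{Ta}, $K$-theory satisfies excision for a Milnor square whose surjection $B\to B'$ from the initial vertex satisfies $B'\otimes_B^LB'=B'$. So it does for the closed cover of $\mathrm{Spec}\,R_I$ by $\mathrm{Spec}\,R_{\{i\}}$ and $\mathrm{Spec}\,R_{I\sm\{i\}}$. By induction on $|I|$, Zariski descent and continuity,
$$\varinjlim_\nu K(D_\nu)=K(D_\infty)=\mathop{\rm holim}_{J\neq\emptyset}K(D_{\infty,J})=\varinjlim_\nu\mathop{\rm holim}_{J\neq\emptyset}K(D_{\nu,J})=\varinjlim_\nu KH(D_\nu).$$
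The last equality holds because $KH$ satisfies descent for closed covers and the $D_{\nu,J}$ are smooth. Take $P'=P_\nu$ with $\nu$ large.
\end{proof}

\begin{para}\label{setting}
We prove Theorem \ref{main} by induction on $q$. For $q=0$, the group $H^j_c(U,\Q(0))$ is computed by the complex of the $H^0$ of the strata of a normal crossing compactification. It therefore equals $W_0H^j_{c,B}(U)$.

Until the end of Section 6, \emph{we fix $q\geq1$ and assume the conclusion of Theorem {\rm\ref{main}} for all twists $<q$}. By \ref{conv} (a), this gives

\medskip
(WL) If $V$ is projective and smooth of pure dimension, $V'$ is a smooth ample divisor (empty if $\dim V=0$), $r<q$, and $j<\dim V$, then $H^j(V,V';\Q(r))=0$.
\medskip

We consider the following data.

\medskip
(i) A connected projective smooth variety $P$ of dimension $n\geq2q+1$.

(ii) A reduced simple normal crossing divisor $D=\{s=0\}$ on $P$ such that $L=\cO(D)$ is ample and globally generated.

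(iii) Vector bundles $\cE_1,\cE_2$ on $D$ such that the Betti class of $z=\ch_q(\cE_1)-\ch_q(\cE_2)\in H^{2q}(D,\Q(q))$ is the restriction of some $\beta\in H^{2q}_B(P)$.
\end{para}

\begin{lem}\label{reduce}
To prove Theorem $\ref{main}$, it is enough to show that in $\ref{setting}$ the class $z$ always lies in the image of $H^{2q}(P,\Q(q))$.
\end{lem}

\begin{proof}
Let $U$ be connected and let $f\in H^j_c(U,\Q(q))$ have Betti class $0$. Since $\Q[-1]$ is a direct summand of $h_c(\Gm)$, we may replace $U$ by $U\times\Gm^{2q+1-j}$ and assume $j=2q+1\leq n$. Write $U=P\sm D$, where $D$ is a simple normal crossing divisor and $\sum a_iD_i$ is ample for some $a_i>0$. Pullback to a smooth finite cover of $U$ is injective on $H^*_c$, so we are free to replace $P$ by such covers.

A Kawamata cover with ramification index $(\prod_l a_l)/a_i$ along $D_i$ makes the reduced divisor $D$ ample. Since $H^{2q+1}(P,\Q(q))=0$, the class $f$ is the boundary of some $z\in H^{2q}(D,\Q(q))$, and the Betti class of $z$ extends to $P$. By \ref{conv} (b) and Proposition \ref{K}, after a further cover and multiplication by an integer, $z$ is as in (iii).

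Finally, let $L^m$ be very ample. Pull back $P\subset\bP^N$ by a general translate of the map raising the coordinates to the $m$-th power. By Kleiman's transversality theorem \cite{Kl}, $P$ stays smooth and $D$ stays a reduced simple normal crossing divisor. Now $L$ differs from a globally generated line bundle by a torsion line bundle, which we trivialize on an \'etale cover. This gives (ii). If $z$ extends to $P$, then $f=0$.
\end{proof}

\section{Preparation on nearby cycles}

\begin{para}\label{nc}
Let $\cM$ be a variety over $\bA^1=\mathrm{Spec}\,\C[t]$, with fiber $\cM_0$ over $0$. Let $\Psi_\cM\in\DM(\cM_0)$ be Ayoub's unipotent nearby cycles of $\Q$ (\cite{Ay1} Chapter 3; see \cite{AJ} 2.5 for a summary). We have $\Psi_{\bA^1}=\Q$. A morphism $p:\cM'\to\cM$ over $\bA^1$ gives a map $p^*\Psi_\cM\to\Psi_{\cM'}$, compatible with composition. In particular, there is a unit $\Q\to\Psi_\cM$. We have the following.

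\medskip
(i) If $p$ is smooth, then $p^*\Psi_\cM\cong\Psi_{\cM'}$.

(ii) If $p$ is projective and is an isomorphism over $t\neq0$, then $\Psi_\cM\cong p_*\Psi_{\cM'}$.

(iii) If $\cM$ is strictly semistable and $C$ is a component of $\cM_0$, then $\Psi_\cM|_C=j_*\Q$, where $j$ is the inclusion in $C$ of the complement of the other components (\cite{Ay1} 3.3.44).
\medskip

Recall also that if $j$ is the inclusion of the complement of a simple normal crossing divisor $\bigcup C_i$ in a smooth variety, then $j_*\Q$ is a successive extension of the $\Q_{C_K}(-|K|)[-|K|]$, where $K$ runs over all sets of indices.
\end{para}

\begin{lem}\label{eta}
For $\cU_k=\{u_1\cdots u_k=t\eta\}\subset\bA^{k+2}$, the unit $\Q\to\Psi_{\cU_k}$ is an isomorphism along $\eta=0$.
\end{lem}

\begin{proof}
By symmetry, it suffices to check this along $u_1=\eta=0$. Let
$$\cB=\{\lambda u_2\cdots u_k=t\mu\}\subset\bP^1\times\bA^{k-1}\times\bA^1,$$
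and let $\cU'$ be the line bundle over $\cB$ formed by the vectors $(u_1,\eta)$ on the line $(\lambda:\mu)$. Both $\cU'\to\cU_k$ and $\cB\to\bA^{k-1}\times\bA^1$ are as in \ref{nc} (ii). The inverse image of $\{u_1=\eta=0\}$ in $\cU'$ is the zero section $\cB$. By \ref{nc} (i), (ii) and proper base change, the restriction of $\Psi_{\cU_k}$ in question is the direct image of $\Psi_\cB$, which is $\Q$.
\end{proof}

\begin{para}\label{local}
In the situation of \ref{setting}, choose a smooth divisor $H=\{s'=0\}\in|L|$ transversal to $D$. By a \emph{stratum}, we mean one of the varieties $D_J$, $D_J\cap H$ with $J\neq\emptyset$.

Near $p\in D$, trivialize $L$ and write $s=u_1\cdots u_k$, where the $u_i$ define the components through $p$. If $p\notin H$, we take $s'$ as the trivialization. Let $\cU=\cU_k$ if $p\in H$, and let $\cU$ be the slice $\eta=1$ of $\cU_k$ otherwise. The functions $u_i$ and $\eta=s'$ define a smooth map from a neighborhood of $p$ in $D$ to $\cU_0$. We call a $D$-scheme \emph{transversal} if, for every $p$, it is smooth over $\cU_0$ at its points over $p$.
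\end{para}

\begin{para}\label{models}
We define two models of $P\times\Gm$ over $\bA^1$. Let $\cP_1$ be the blow-up of $P\times\bA^1$ along $D\times\{0\}$. It is given by
$$(s-ts')w'=tx',$$
where $(x':w')$ are the fiber coordinates of the projective completion of $L$, with $x'/w'\in L$. Let $F$ be its special fiber, and let $Y=\{x'=t=0\}\subset F$. Then $Y\cong D$. Let $\rho:\cP_2\to\cP_1$ be the blow-up along $Y$, given over the chart $w'=1$ by $x'w=tx$. Then
$$\cP_{2,0}=F\cup_YR,$$
where $R$ is the projective completion of $L|_D$, with fiber coordinates $(x:w)$, and $Y=\{w=0\}$ in $R$. Put $\Psi_i=\Psi_{\cP_i}$ and
$$\cF=\Psi_1|_Y\in\DM(D).$$
By \ref{nc} (ii), pullback gives an isomorphism
\begin{equation}\label{PF}
H^*(P,\Q(q))\cong H^*(F,\Psi_1(q)).
\end{equation}

Near $Y$, the model $\cP_1$ is given by $s=t(s'+x')$. Near $R\sm Y$, the model $\cP_2$ is given by $s=t(s'+tx)$. These two, and the pencil $\{s=ts'\}=\{x'=0\}\subset\cP_1$, map compatibly to $\cU$ by means of $\eta=s'+x'$ (if $p\notin H$, use the functions $u_1/\eta,u_2,\dots,u_k$). All three maps are smooth at the points considered. So \ref{nc} (i) shows that $\cF$ is locally the pullback of $\Psi_\cU$, that it is the nearby cycles of the pencil, and that $\rho^*\Psi_1\to\Psi_2$ is an isomorphism outside $Y$.
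\end{para}

\begin{lem}\label{F}
$(1)$ The cone $\Phi$ of $\Q\to\cF$ is a successive extension of objects $\iota_{J!}\Q(-a)[-c]$ with $a\geq1$ and $c\geq|J|-1$, where $\iota_J:D_J\sm H\to D$ is the inclusion.

$(2)$ $\cF$ is a successive extension of objects $\Q_V(-a)[-c]$, where $V$ is a stratum, $a\geq0$, and $c\geq n-1-\dim V$.

$(3)$ There is a distinguished triangle $\rho^*\Psi_1\to\Psi_2\to i_*\cF(-1)[-1]$, where $i$ is the inclusion of $Y$.
\end{lem}

\begin{proof}
(1) We have $\Phi|_{D\cap H}=0$ by Lemma \ref{eta}. Outside $H$, the pencil is strictly semistable along $t=0$. By Mayer--Vietoris, $\Phi$ is a successive extension of the $\Phi|_{D_I}[1-|I|]$. Choose $i\in I$ and apply \ref{nc} (iii) to $D_i$. Then, outside $H$, the object $\Phi|_{D_I}$ is a successive extension of the $\Q_{D_{I\cup K}}(-|K|)[-|K|]$ with $K\neq\emptyset$, $i\notin K$. This gives (1), and (2) follows.

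(3) The cone is of the form $i_*C$ by \ref{models}. The composite $\Psi_1\to\rho_*\rho^*\Psi_1\to\rho_*\Psi_2$ is an isomorphism. The cone of the first arrow is $i_*\cF(-1)[-2]$, by the projective bundle formula for $R\to Y$, and the cone of the second is $i_*C$. Hence $C\cong\cF(-1)[-1]$.
\end{proof}

\begin{lem}\label{ss}
Blow up, one after another, the strict transforms of all irreducible components of $\cP_{2,0}$. The resulting model $\tilde\cP\to\cP_2$ is strictly semistable.
\end{lem}

\begin{proof}
Along the special fiber, $\cP_2$ is locally smooth over a variety of the form $\{\prod u_i=\prod y_j\}\times\bA^r$. Here at most one $y_j$ is called $\eta$, and $t$ is the product of the other $y_j$ and of the coordinates of $\bA^r$. For example, the equation along $Y$ is $u_1\cdots u_k=x'w\eta$ with $t=x'w$, and along $w'=0$ the function $w'$ counts as one of the $u_i$. Each $\{u_i=y_j=0\}$ with $y_j\neq\eta$ is a component of the special fiber. Blowing it up gives two charts of the same form, in which $u_i$ or $y_j$ has moved to the factor $\bA^r$.

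At the end, all components are Cartier divisors. So at each point, at most one $u_i$ or at most one $y_j$ vanishes. Then the total space is smooth, and $t$ is a unit times a product of distinct local coordinates.
\end{proof}

\section{Study of a divisor through the cycle}

We now choose a divisor $\Sigma\subset D$ containing the support of $z$, and a family of curves degenerating along it. To make everything transversal, we work first on a homogeneous space.

\begin{para}\label{G}
Choose $l$ such that the $\cE_i\otimes L^l$ are globally generated. Then choose $m$ such that $M=L^{m-1}\otimes\bigotimes_i\det(\cE_i\otimes L^l)^{-1}$ is globally generated on $D$. Generating sections of $\cE_1\otimes L^l$, $\cE_2\otimes L^l$, $M$ and $L$ define a finite morphism $\varphi:D\to G$ to a product of four Grassmannians. There are a line bundle $\cL$, an ample line bundle $\cA$, and a class $\zeta\in\CH^q(G)_\Q$ such that
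$$\varphi^*\cL\cong L,\qquad\varphi^*\cA\cong L^m,\qquad\varphi^*\zeta=z.$$
Write $\zeta=\sum n_j[Z_{G,j}]$ with distinct irreducible $Z_{G,j}$, and let $Z_G=\bigcup Z_{G,j}$.

Take an embedded resolution $G_1\to G$ of $Z_G$ with centers over $\Sing Z_G$. Let $\hat Z\subset G_1$ be the smooth strict transform. Let $\tilde G$ be the blow-up of $G_1$ along $\hat Z$, with exceptional divisor $E_0$. The reduced inverse image $E\subset\tilde G$ of $Z_G$ is a simple normal crossing divisor.

Choose an ample line bundle $\cA_1=\cA^d(-\Delta)$ on $G_1$, with $\Delta$ effective and exceptional. Passing to a power, we may assume that $d$ is even, $I_{\hat Z}\otimes\cA_1$ is globally generated, and $\cA_1(-E_0)$ is very ample on $\tilde G$. Let $g$ be a general section of $I_{\hat Z}\otimes\cA_1$. It defines a smooth ample divisor $\tilde\Sigma\subset\tilde G$ transversal to $E$. As a section of $\cA^d$, it defines a divisor $\Sigma_G\supset Z_G$ on $G$.

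The differential $dg$ is a general section of a globally generated bundle of rank $q$ on $\hat Z$. So it is transversal to the zero section, and its zero locus meets the inverse image of $\Sing Z_G$ in a set of smaller dimension. Let $S_G\subset Z_G$ be the union of $\Sing Z_G$ and the image of this zero locus. Then $S_G$ has codimension $\geq q+1$ in $G$, and $Z_G\sm S_G$ and $\Sigma_G\sm S_G$ are smooth. Near a point of $S_G\sm\Sing Z_G$, we have
\begin{equation}\label{node}
Z_G=\{f_1=\dots=f_q=0\},\qquad g=f_1f_1'+\dots+f_qf_q',
\end{equation}
where the $f_i,f_i'$ are part of a system of local coordinates.
\end{para}

\begin{para}\label{cap}
Let $G'\to G$ be the $\Gm$-torsor of isomorphisms $\cA\cong\cL^m$. It is homogeneous under a product of general linear groups, and $\varphi$ lifts to $G'$. Put $2e=md$. On $G'$, we regard $g$ as a section of $\cL^{2e}$. Let $A_G$ be the double cover
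$$y^2=x^{2e}+g\,w^{2e}$$
of the projective completion of $\cL$ over $G'$. It is a flat family of curves with two disjoint sections $Y_\pm=\{w=0,\ y=\pm x^e\}$. Over $\Sigma_G$, it is the union of the two $\bP^1$-bundles $\ell_\pm=\{g=0,\ y=\pm x^e\}$. The bundle $\ell_\pm$ meets $Y_\pm$ but not $Y_\mp$. The singular locus of $A_G$ is contained in the part of $\{x=y=0\}$ over $S_G$. Let $\tilde A_G\to A_G$ be a resolution by blow-ups with centers over the singular locus.

Let $W_j\subset\tilde A_G$ be the closure of the part of $\ell_+$ over $Z_{G,j}\sm S_G$. Near $Y_+$, it is the inverse image of $Z_{G,j}$ under a smooth map. So the class $\sum n_j[W_j]\in\CH^q(\tilde A_G)_\Q$ restricts to $\zeta$ on $Y_+$ and to $0$ on $Y_-$.
\end{para}

\begin{para}\label{general}
Replace $\varphi:D\to G'$ by a general translate. This does not change $\varphi^*\cL$ or $\varphi^*\zeta$. Denote the pullbacks to $D$ by $S\subset Z\subset\Sigma$, $\tilde A\to A$, $Y_\pm$ and $\ell_\pm$. We obtain a class
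$$\omega\in H^{2q}(\tilde A,\Q(q))\quad\text{with}\quad\omega|_{Y_+}=z,\quad\omega|_{Y_-}=0.$$

By \cite{Kl}, the fiber product of any stratum $V$ with any of the finitely many schemes $T$ over $G$ or $G'$ considered above has the expected dimension, and it is smooth if $T$ is smooth. In particular, $Z\cap V$ and $S\cap V$ have codimension $\geq q$ and $\geq q+1$ in $V$, respectively. The fiber of $D\to\cU_0$ through $p$ is a stratum. So the Jacobian criterion shows that the pullback to $D$ of a smooth $T$ is transversal. Thus $\tilde A$, $\Sigma\sm S$ and $Z\sm S$ are transversal.
\end{para}

\begin{prop}\label{van}
$(1)$ $H^*(D,\cF(q))\to H^*(D\sm S,\cF(q))$ is bijective.

$(2)$ $H^j(D,\cF(q-1))\to H^j(\Sigma\sm Z,\cF(q-1))$ is surjective for $j=2q-2$ and injective for $j=2q-1$.

$(3)$ $H^{2q-2}(P,\Q(q-1))\to H^{2q-2}(D,\cF(q-1))$ is surjective.

$(4)$ $H^{2q}(D,\Q(q))\to H^{2q}(D,\cF(q))$ is injective.
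\end{prop}

\begin{proof}
(1) follows from Lemma \ref{F} (2) and \ref{conv} (a). In the same way, removing $Z$ does not change the cohomology of $\cF(q-1)$ on $D$.

For (2), it therefore suffices to show $H^{2q-1}(D\sm Z,\Sigma\sm Z;\cF(q-1))=0$. By Lemma \ref{F} (2) and $n\geq2q+1$, this reduces to
$$H^j(V\sm Z,(V\cap\Sigma)\sm Z;\Q(r))=0\quad\text{for strata $V$, $j<\dim V$ and $r<q$.}$$
Let $\tilde V=V\times_G\tilde G$, and let $\tilde V_K$ be the strata of the pullback of $E$, including $\tilde V_\emptyset=\tilde V$. Each $\tilde V_K$ is projective and smooth of dimension $\dim V-|K|$. It is finite over $\tilde G$, so $\tilde\Sigma$ cuts out a smooth ample divisor $\tilde\Sigma_K$ on it. Since $V\sm Z=\tilde V\sm E$, the group in question is built from the groups $H^{j-|K|}(\tilde V_K,\tilde\Sigma_K;\Q(r-|K|))$. These vanish by (WL).

By Lemma \ref{F} (1) and (WL) for the pairs $(D_J,D_J\cap H)$, we have $H^j(D,\Phi(r))=0$ for $j\leq2q-1$ and $r\leq q$. This gives (4). It also gives (3), because $H^{2q-1}_c(P\sm D,\Q(q-1))=0$ by the induction hypothesis.
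\end{proof}

\section{Construction of a log smooth variety with test cycles}

Let $D^\circ$ be the smooth locus of $D$ with $H$ removed. On $D^\circ$, we have $\cF=\Q$. Let $A^\circ$ be the part of $\tilde A\sm(Y_+\cup Y_-)$ over $D^\circ$. It is smooth.

\begin{prop}\label{test}
There are $q$-dimensional cycles $\gamma_1,\dots,\gamma_N$ with compact support in $A^\circ$ which have the following property. If $c\in H^{2q}(\tilde A,\cF(q))$ satisfies $\langle\gamma_i,c\rangle=0$ for all $i$, then
$$c|_{Y_+}-c|_{Y_-}\in H^{2q}(D,\cF(q))$$
lies in the image of $H^{2q}(P,\Q(q))$.
\end{prop}

The proof is given in \ref{sigma}--\ref{gamma}.

\begin{para}\label{sigma}
Let $c\in H^{2q}(\tilde A,\cF(q))$ be arbitrary. Over $D\sm S$, we have $\tilde A=A$. Let $\pi_\pm:\ell_\pm\to\Sigma\sm S$ be the projections, and put
$$\sigma(c)=\pi_{-*}(c|_{\ell_-})-\pi_{+*}(c|_{\ell_+})\in H^{2q-2}(\Sigma\sm S,\cF(q-1)).$$
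The sections $y\mp x^e$ belong to the same line bundle on $A$. Since $(y-x^e)(y+x^e)=gw^{2e}$, their divisors are $2eY_\pm+\ell_\pm$. Multiply the resulting equality of Chern classes by $c$ and push it forward to $D\sm S$. By \ref{conv} (c), we get
\begin{equation}\label{abel}
2e\,(c|_{Y_+}-c|_{Y_-})=i_{\Sigma*}\sigma(c)\quad\text{in }H^{2q}(D\sm S,\cF(q)).
\end{equation}

By Proposition \ref{van} (2), (3), there is $a\in H^{2q-2}(P,\Q(q-1))$ such that $\sigma(c)-a$ vanishes on $\Sigma\sm Z$. Purity applies to the transversal schemes $Z\sm S\subset\Sigma\sm S$. So $\sigma(c)-a$ is the Gysin image of an element $\lambda$ of $H^0(Z\sm S,\cF)$. This group is $H^0(Z\sm S,\Q)$, by Lemma \ref{F} (1) and the vanishing in negative twists. Thus
\begin{equation}\label{lambda}
\sigma(c)=a+\lambda[Z]
\end{equation}
for a locally constant function $\lambda$ on $Z\sm S$.

Suppose that $\lambda=0$. Since $\cO(\Sigma)=L^{2e}$, formula \eqref{abel} and Proposition \ref{van} (1) give $c|_{Y_+}-c|_{Y_-}=c_1(L)\,a$, which comes from $P$. It remains to express the value of $\lambda$ on each irreducible component $Z_i$ of $Z$ as an intersection number $\pm\langle\gamma_i,c\rangle$.
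\end{para}

\begin{lem}\label{point}
Each $Z_i$ contains a point $p\in D^\circ$ which maps to $S_G\sm\Sing Z_G$.
\end{lem}

\begin{proof}
By \ref{general}, $Z_i$ is the image of a connected component $\hat Z_i$ of some $D_l\times_G\hat Z$. This component is projective and smooth of dimension $\delta=n-1-q\geq q$. Suppose that $dg$ has no zero on it. Then the complement of $\tilde\Sigma$ in $\hat Z_i\times_{\hat Z}E_0$ is an $\bA^{q-1}$-bundle over $\hat Z_i$, so it has non-zero cohomology in degree $2\delta$. But it is affine of dimension $\delta+q-1<2\delta$, a contradiction.

Hence the zero locus of $dg$ on $\hat Z_i$ is non-empty, of pure dimension $\delta-q$. By \ref{G} and \ref{general}, its parts over $D\sm D^\circ$ and over $\Sing Z_G$ have smaller dimension.
\end{proof}

\begin{para}\label{gamma}
We work over a neighborhood of such a point $p$. By transversality, \eqref{node} holds there in local coordinates on $D$. Let $\hat\Sigma$ be the blow-up of $\Sigma$ along $S$. It is smooth, and its fiber over $p$ is a smooth quadric $Q$ of dimension $2q-2$. Let $\kappa=\Lambda-\Lambda'$ be the difference of two $(q-1)$-planes in $Q$ from the two rulings; for $q=1$, these are the two points of $Q$.

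The cycle $\kappa$ is orthogonal to classes coming from $D$. Being primitive on $Q$, it is also orthogonal to classes supported on the exceptional divisor. The strict transform of $Z$ cuts $Q$ in a $(q-1)$-plane, so its intersection number with $\kappa$ is $\pm1$. By \eqref{lambda}, every Betti class $\hat\sigma$ on $\hat\Sigma$ which extends $\sigma(c)$ therefore satisfies
$$\langle\kappa,\hat\sigma\rangle=\pm\lambda|_{Z_i}.$$

Choose smooth projective modifications $T_\pm$ of $\ell_\pm\times_\Sigma\hat\Sigma$, isomorphic over $\Sigma\sm S$, on which the rational maps $\tau_\pm$ to $\tilde A$ are morphisms. Let $\mu_\pm:T_\pm\to\hat\Sigma$ be the projections. We may take $\hat\sigma=\mu_{-*}\tau_-^*c-\mu_{+*}\tau_+^*c$. Then $\langle\kappa,\hat\sigma\rangle=\langle\gamma_i,c\rangle$, where $\gamma_i$ is a cycle representing
$$\tau_{-*}\mu_-^!\kappa-\tau_{+*}\mu_+^!\kappa\in\CH_q(\tilde A_p).$$
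Here $\mu_\pm^!$ are the refined pullbacks. This cycle does not depend on $c$.

The fiber $\tilde A_p$ is the union of the inverse image of the point $x=y=0$, which is compact and lies in $A^\circ$, and of two curves meeting $Y_+$ and $Y_-$, respectively. If $q\geq2$, these curves cannot occur in $\gamma_i$. If $q=1$, their coefficients are $\langle\gamma_i,[Y_\pm]\rangle$. These vanish, because $\sigma([Y_\pm])=\mp1$ is constant and $\kappa$ has degree $0$. So $\gamma_i$ has compact support in $A^\circ$. This completes the proof of Proposition \ref{test}.
\end{para}

\begin{para}\label{X}
The double cover $A\to R$ is \'etale near $Y$ and split over $Y$. Hence it extends to a double cover of $\cP_{2,0}=F\cup_YR$ which is split over $F$. Replacing $A$ by $\tilde A$, we obtain a projective morphism
$$\nu:X_1=F_+\cup_{Y_+}\tilde A\cup_{Y_-}F_-\longrightarrow\cP_{2,0},$$
which is \'etale near the two copies $F_\pm$ of $F$. With $\tilde\cP$ as in Lemma \ref{ss}, define
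$$X=X_1\times_{\cP_{2,0}}\tilde\cP_0,$$
and endow it with the pullback of the log structure of $\tilde\cP_0$.

Then \emph{$X$ is a semistable log variety}. Indeed, near the parts over $F_\pm$, it is \'etale over $\tilde\cP_0$. Over $R\sm Y$, the model $\tilde\cP$ is locally the pullback of the corresponding semistable blow-up $\tilde\cU$ of $\cU$. Since $\tilde A$ is transversal, $X$ is Zariski locally smooth over $\tilde\cU_0$ there.

The map $X\to X_1$ is an isomorphism over $A^\circ$. So the $\gamma_i$ are cycles in the smooth locus of $X$.
\end{para}

\section{Proof of Theorem \ref{main}}

Put $\cG=\nu^*\rho^*\Psi_1\in\DM(X_1)$. It restricts to $\Psi_1$ on $F_\pm$, to $\cF$ on $\tilde A$, and to $\Q$ on $A^\circ$.

\begin{lem}\label{descend}
Let $X'$ be a log modification of $X$, and let $b\in H^{2q}(X',\Q(q))$. There is a class in $H^{2q}(X_1,\cG(q))$ which coincides with $b$ on $A^\circ$.
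\end{lem}

\begin{proof}
The cones of the fan of $X$ are copies of faces of $\mathbb R_{\geq0}^r$, where $r$ is the number of components of $\tilde\cP_0$. Any finite subdivision of them is refined by cutting $\mathbb R_{\geq0}^r$ with finitely many rational hyperplanes. So we may assume $X'=X_1\times_{\cP_{2,0}}\cP'_0$ for a projective toroidal modification $\cP'\to\tilde\cP$ which is an isomorphism over $t\neq0$. By \ref{nc} (ii) and proper base change, the unit $\Q\to\Psi_{\cP'}$ sends $b$ to a class
$$b_1\in H^{2q}(X_1,\nu^*\Psi_2(q))$$
which coincides with $b$ on $A^\circ$.

By Lemma \ref{F} (3), the obstruction to lifting $b_1$ to $\cG(q)$ is a pair of classes $r_\pm\in H^{2q-1}(Y_\pm,\cF(q-1))$. Over $\Sigma\sm Z$, the map $\nu$ identifies $\ell_+$ with $\rho^{-1}(\Sigma\sm Z)\subset R$. Since $\rho_*\Psi_2=\Psi_1$, every cohomology class of $\Psi_2(q)$ on this scheme comes from $\rho^*\Psi_1(q)$. Hence $r_+$ vanishes on $\Sigma\sm Z$, and $r_+=0$ by Proposition \ref{van} (2). The same argument with $\ell_-$ gives $r_-=0$.
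\end{proof}

\begin{para}
Consider the Betti class of $\omega$ on $\tilde A$, the pullback of $\beta$ to $F_+$, and $0$ on $F_-$. They agree on $Y_+$ and on $Y_-$. By Mayer--Vietoris, they are the restrictions of a class in $H_B^{2q}(X_1)$. Its pullback $\alpha\in H^{2q}_B(X)$ satisfies $\langle\gamma_i,\alpha\rangle=\langle\gamma_i,\omega\rangle$.

Suppose that a linear combination of the $\gamma_i$ is orthogonal to $H^{2q}(X_1,\cG(q))$. By Lemma \ref{descend} and $(\LS_q)$, it is homologous to zero on $X$, and so it is orthogonal to $\alpha$. By linear algebra, there is therefore $b\in H^{2q}(X_1,\cG(q))$ with
$$\langle\gamma_i,b\rangle=\langle\gamma_i,\omega\rangle\quad\text{for all }i.$$

Apply Proposition \ref{test} to $c=b|_{\tilde A}-\omega$. We find that
$$b|_{Y_+}-b|_{Y_-}-z\in H^{2q}(D,\cF(q))$$
comes from $H^{2q}(P,\Q(q))$. The classes $b|_{Y_\pm}$ extend to $F_\pm$, so they come from $H^{2q}(P,\Q(q))$ by \eqref{PF}. Hence the image of $z$ in $H^{2q}(D,\cF(q))$ comes from $P$. By Proposition \ref{van} (4), so does $z$ itself. By Lemma \ref{reduce}, Theorem \ref{main} is proved.
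\end{para}

\section{Proof of Theorem \ref{cons}}

We use the fact that the Betti class of an element of $H^j_c(U,\Q(q))$ is a Hodge class of weight $2q$.

\begin{para}
For (3), apply Theorem \ref{main} to $U=V\sm V'$. The bound $j\leq2q+1$ is harmless here, since $H^j(V,V';\Q(q))=0$ for $j>2q+1$ by \ref{conv} (a).

For $V=\mathrm{Spec}\,\C$, statement (1) is the case $n=0$ of Theorem \ref{main}. If $V$ is projective and smooth over $\C$ and $j\leq0$, then (3) embeds $H^j(V,\Q(q))$ in the cohomology of a finite set of points. A general smooth $V$ over $\C$ is treated by a normal crossing compactification, whose boundary strata contribute only groups of negative degree. Finally, motivic cohomology commutes with limits of schemes with affine transition maps, and extension of the base field is injective on it. So the case of an arbitrary field of characteristic $0$ reduces to smooth schemes over $\Q$, and then over $\C$.
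\end{para}

\begin{para}
For (2), we may assume that $k$ is the function field of a geometrically connected projective smooth variety $V$ over the number field $k_0$. By localization and (1), $H^1(k,\Q(q))=H^1(V,\Q(q))$ for $q\geq2$.

Let $C$ be a connected projective smooth complex curve and $x\in C$. Then $H^1_{c,B}(C\sm\{x\})$ is pure of weight $1$, so $H^1(C,x;\Q(q))=0$ by Theorem \ref{main}. Together with (3), this shows that $H^1(V_\C,\Q(q))$ is detected at one point, which we may choose to be algebraic. Hence $H^1(V_{\overline\Q},\Q(q))=H^1(\overline\Q,\Q(q))$. Taking Galois invariants gives (2).
\end{para}

\begin{lem}\label{affine}
Let $M$ be the degree $1$ part of $h(C)$ for a connected projective smooth curve $C$, or the primitive part of $h(V)(-1)[-2]$ for a smooth hypersurface $V$. Then $M$ is a direct summand of $h_c(U)$ for a smooth affine variety $U$, and the Betti realization of $M$ is concentrated in degree $\dim U$.
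\end{lem}

\begin{proof}
Let $C'\subset C\times C$ be the inverse image of a general very ample curve in $\mathrm{Sym}^2C$. Let $U\subset C'$ be the complement of the diagonal. The parts of $h_c(U)$ and $h(C')$ which are anti-invariant for the involution coincide. The Lefschetz theorem embeds $H^1_B(C)\cong H^1_B(C\times C)^-$ in $H^1_B(C')^-$. The assertion follows from Poincar\'e's complete reducibility.

For $V=\{f=0\}\subset\bP^m$ of degree $d$, let $U=\{y^2=1-f(x)\}\subset\bA^{m+1}\times\bA^1$. It is smooth of dimension $\dim V+2$. Let $\tilde U$ be its blow-up at the two points with $x=0$. We take the parts of $h_c$ which are invariant under $\mu_d$, acting on $x$, and anti-invariant under $y\mapsto-y$. Over $\bP^m\sm V$, the quotient $\tilde U/\mu_d$ is the product with the $y$-line, which contributes nothing. Over $V$, it consists of two copies of a line bundle. So the part in question of $h_c(\tilde U)$ is $h(V)(-1)[-2]$. By the blow-up formula, the part of $h_c(U)$ is a complement in it of the Tate motives given by the powers of the hyperplane class.
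\end{proof}

\begin{para}
Shift the motives $M$ of Lemma \ref{affine} so that their Betti realizations lie in degree $0$. Let $\cS\subset\DM(\C)$ be the full subcategory generated by them and by the $\Q(r)$ under tensor products, direct sums and direct summands. It is stable under duals, because the generators are self-dual up to twist. We claim that for $V,V'\in\cS$,
\begin{equation}\label{neg}
\Hom(V,V'[i])=0\ \ (i<0),\qquad\Hom(V,V')\hookrightarrow\Hom(V_B,V'_B).
\end{equation}
By duality, we may assume $V=\Q$ and $V'=M(q)[n]$, where $M$ is a tensor product of motives as in Lemma \ref{affine} and has its cohomology in degree $n$. Then $M$ is a Chow motive, so $\Hom(\Q,M(q)[n+i])=0$ if $n+i>2q$. It is also a summand of $h_c(U)$ for a smooth affine $U$ of dimension $n$. So Theorem \ref{main} applies if $n+i\leq2q$ and $q\geq0$, and the group is zero if $q<0$. This proves \eqref{neg}.

By \eqref{neg}, there is no non-zero morphism between objects of $\cS$ of different weights, and the morphisms in a fixed weight are those of homological motives. These are numerical motives, by $(\LS)$ for smooth varieties. Hence $\cS$ is a semisimple abelian category by Jannsen's theorem \cite{J2}.

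Let $\cM$ be the closure of $\cS$ under extensions. By \eqref{neg}, there is no morphism of negative degree between objects of $\cM$. By induction on the length, the cone of a non-zero morphism from a simple object of $\cS$ to an object of $\cM$ lies in $\cM$. By a second induction, the cone of any morphism in $\cM$ is an extension of an object of $\cM$ by an object of $\cM[1]$. Thus $\cM$ is the heart of a bounded $t$-structure on the triangulated category which it generates (\cite{BBD} 1.2.4, 1.3.13; compare \cite{Le}). A triangulated category with a bounded $t$-structure is idempotent complete, so this is the category in (4). The heart $\cM$ is stable under tensor products and duals, and the Betti realization is exact and faithful on it. This proves (4).

For an abelian variety $A$, we have $h(A)=\bigoplus_ih^i[-i]$ with $h^i=\bigwedge^ih^1$ (\cite{Ku}), and $h^1$ is a summand of the corresponding motive of a curve. So $h^i\in\cS$. Since $\CH^q_{(s)}(A)=\Hom(\Q,h^{2q-s}(q)[s])$, statement (5) follows from \eqref{neg}.
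\end{para}

\appendix
\section{Appendix. Mixed motives and the log standard conjecture}

We prove Theorem \ref{converse} and relate $(\LS_q)$ to the Hodge conjecture of \cite{KNU}.

\begin{para}\label{star}
Let $X$ be a connected semistable log variety of dimension $n$, and let $\theta$ be an ample class. Let $H^j(X)^\flat$ be the rational cohomology of a fiber of $X^{\log}\to S^1$, with its limit mixed Hodge structure and its monodromy logarithm. The hard Lefschetz theorem holds for it, and the cup product and the trace make the primitive parts polarized mixed Hodge structures (\cite{Fu}, \cite{FN}).

Let $\gamma$ be a $q$-dimensional cycle in the smooth locus which is not homologous to zero on $X$. Put $p=n-q$. Then $\gamma$ has a class in $H^{2p}(X,\Q(p))$. Its image $c\in H^{2p}(X)^\flat(p)$ is a Hodge class killed by the monodromy logarithm, and $\mathrm{tr}(c\cdot a)=\langle\gamma,a\rangle$ for all $a$. In particular, $c\neq0$. Let $c=\sum_i\theta^ic_i$ be the primitive decomposition, and put
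$$*c=\sum_i(-1)^{p-i}\theta^{n-2p+i}c_i\in H^{2q}(X)^\flat(q).$$
Each $c_i$ is again a Hodge class killed by the monodromy logarithm. If it is non-zero, so is its image in the graded piece of middle weight, where the polarization applies. Hence
$$\langle\gamma,*c\rangle=\sum_i(-1)^{p-i}\,\mathrm{tr}(\theta^{n-2p+2i}c_i^2)>0.$$
Thus $(\LS_q)$ holds as soon as $*c$ comes from $H^{2q}(X',\Q(q))$ for some $X'$. This is predicted by \cite{KNU} A.14 (2).
\end{para}

\begin{para}
We construct a motive for $H^*(X)^\flat$. The log structure gives a line bundle $L_i$ with a section for each component $X_i$, and a trivialization of $\bigotimes L_i$. Since $X$ is projective, the $L_i$ and this trivialization are pulled back from line bundles $\cL_i$ on a product of projective spaces. Let $\cM$ be the total space of $\bigoplus\cL_i$. Multiplication of the coordinates makes $\cM$ strictly semistable over $\bA^1$, and the sections define a strict morphism $X\to\cM_0$ over the log point.

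Let $M\in\DM(\C)$ be the direct image of the pullback of $\Psi_\cM$ to $X$. It is a geometric motive, and its Betti cohomology is $H^*(X)^\flat$ by \cite{Ay2}. There is a monodromy triangle
$$\chi\longrightarrow\Psi_\cM\overset{N}\longrightarrow\Psi_\cM(-1),$$
where $\chi$ is the restriction to $\cM_0$ of the direct image of $\Q$ from $\{t\neq0\}$ (\cite{Ay1} 3.6). The operators $\theta$ and $N$ on $M$ commute, and $N$ kills the classes which come from $X$.

Conversely, every class in $\Hom(\Q,M(q)[2q])$ which is killed by $N$ comes from $H^{2q}(X,\Q(q))$. Indeed, it lifts to $H^{2q}(X,\chi(q))$. By \ref{nc}, the remaining obstructions lie in the groups $H^{2q-|J|}(X_J,\Q(q-|J|))$ with $J\neq\emptyset$, and these vanish by \ref{conv} (a).
\end{para}

\begin{para}
Now assume that a motivic $t$-structure exists, and write $H^m(M)$ for the cohomology objects. By conservativity, $\theta^s:H^{n-s}(M)\to H^{n+s}(M)(s)$ is an isomorphism. Hence each $c_i$ is the realization of a morphism in the heart which is killed by $N$. Moreover, $M\cong\bigoplus H^m(M)[-m]$ by Deligne's theorem \cite{De}.

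We use Deligne's canonical lifting from \cite{De}. Let $a:\Q\to H^{n-k}(M)(r)$ be killed by $\theta^{k+1}$. Then there is a unique $\tilde a:\Q\to M(r)[n-k]$ which induces $a$ and such that $\theta^s\tilde a$ has zero image in the cohomology of $\tau_{\geq n+s}M$ for all $s>k$. Indeed, given the earlier conditions, the condition for $s$ concerns only the component in $H^{n+s}(M)$. By the hard Lefschetz theorem, it determines the component of $\tilde a$ in $H^{n-s}(M)$ from the higher components.

The class $N\tilde a$ satisfies the same conditions for $Na$. So $Na=0$ implies $N\tilde a=0$. Applying this to the $c_i$, we lift $*c$ to a class in $\Hom(\Q,M(q)[2q])$ killed by $N$. Hence $*c$ comes from some $b\in H^{2q}(X,\Q(q))$, and $\langle\gamma,b\rangle\neq0$ by \ref{star}. This proves Theorem \ref{converse}.
\end{para}

\end{document}
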